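\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\td}{\tilde}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\title[Blowup of the generalized De Gregorio model]{On the Finite Time Blowup of the Generalized De Gregorio Model for All $a<3/2$}
\author{Claude}
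\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generalized De Gregorio model $\om_t+au\om_x=u_x\om$, $u_x=H\om$, on the real line develops an asymptotically self-similar singularity from $C_c^\infty$ data for every $1<a<3/2$. This was known for $a\le1$ and for $a$ slightly below $3/2$, so the whole range $a<3/2$ is now covered. We also show that for the original model $a=1$, and for all $a$ below a constant $a_*>1$, \emph{every} odd $C_c^\infty$ datum that has one sign on the half line and a nonzero slope at the origin blows up in finite time. The first result rests on a two-sided bound for the logarithmic derivative of the profile that is preserved by the profile equation. The second rests on a Lyapunov functional combining the vorticity with its reciprocal. No computer assistance is used.
\end{abstract}

\maketitle

\section{Introduction}

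The vorticity of an ideal incompressible fluid in three dimensions satisfies
\[
\boldsymbol\om_t+(\mathbf u\cdot\nabla)\boldsymbol\om=\nabla\mathbf u\cdot\boldsymbol\om ,
\]
where $\nabla\mathbf u$ is obtained from $\boldsymbol\om$ by a singular integral of order zero. Vortex stretching, on the right, is quadratic in $\boldsymbol\om$ and favors a singularity. Advection, on the left, has the same scaling and can work against it. We study how much advection a singularity can survive in a one-dimensional model.

\subsection{The De Gregorio model and its generalization}
We consider
\begin{equation}\label{eq:DG}
\om_t+au\om_x=u_x\om,\qquad u_x=H\om,\qquad u(0,t)=0,\qquad x\in\R,
\end{equation}
where $H$ is the Hilbert transform. The case $a=0$ is due to Constantin, Lax and Majda \cite{CLM}, the case $a=1$ to De Gregorio \cite{DG}, and the family to Okamoto, Sakajo and Wunsch \cite{OSW}.

Blowup from smooth data was proved for $a=0$ in \cite{CLM}, for $a<0$ by Castro and C\'ordoba \cite{CC}, and for small $|a|$ by Elgindi and Jeong \cite{EJ}. Chen, Hou and Huang \cite{CHH} proved that for $a=1$ some $C_c^\infty$ data develop an expanding, asymptotically self-similar singularity. Their data are small perturbations of a numerically constructed profile, and their proof is computer assisted. Exact profiles were then constructed for $a=1$ by Huang, Tong and Wei \cite{HTW}, and for all $a\le1$ by Huang, Qin, Wang and Wei \cite{HQWW}. Recently Huang and Li \cite{HL} showed that for each $a\le1$ such a profile is attained asymptotically from some $C_c^\infty$ datum.

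Much less is known for $a>1$. The computations in \cite{LSS} suggested global existence for $a\gtrsim1.3$. However, Hou, Qin and Song \cite{HQS} observed that $-x\sqrt{1-x^2}$ generates an exact solution of constant amplitude for $a=3/2$, and they continued it to a stable local branch of profiles. For $|a-3/2|$ sufficiently small, smooth data near this branch blow up if $a<3/2$ and give global solutions if $a>3/2$. They also proved global regularity for a class of odd data of one sign on the half line when $a\ge2$, and when $a\ge1$ if the slope at the origin vanishes. Two questions are left by these works: whether blowup occurs throughout $1<a<3/2$, and whether for $a\ge1$ it is confined to data near a profile.

\subsection{Main results}
We work with the class
\[
\cD=\{\om_0\in C_c^\infty(\R):\ \om_0\text{ is odd},\ \ \om_0\le0\text{ on }(0,\infty),\ \ \om_0'(0)<0\}.
\]
Our first result answers the first question.

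\begin{thm}\label{thm:ss}
Let $1<a<3/2$. There exist constants $\bar c>\bar b>0$, an odd self-similar profile $\bar W\in H^1(\R)$, which is supported in $[-1,1]$, positive on $(0,1)$ and smooth in $(-1,1)$, and a datum $\om_0\in\cD$ with the following property. The solution of \eqref{eq:DG} blows up at a finite time $T$, and there are functions $B(t),L(t)$ and constants $L_*,\delta_*>0$ such that, as $t\to T^-$,
\[
(T-t)B(t)\to1/\bar b,\qquad (T-t)^{\bar c/\bar b}L(t)\to L_*,\qquad
\big\|B(t)^{-1}\om(L(t)\,\cdot,t)+\bar W\big\|_{H^1}\les(T-t)^{\delta_*}.
\]
\end{thm}

In the terminology of \cite{CHH}, the singularity is expanding and asymptotically self-similar, with scaling exponent $-\bar c/\bar b<-1$. Together with the theorem of \cite{HL} for $a\le1$, this gives the following.

\begin{cor}
For every $a<3/2$, equation \eqref{eq:DG} develops an asymptotically self-similar singularity in finite time from some $C_c^\infty$ datum.
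\end{cor}

Our second result removes the assumption that the datum is close to a profile. It applies in particular to the original De Gregorio model.

\begin{thm}\label{thm:all}
There is an absolute constant $a_*>1$ such that for every $a<a_*$ and every $\om_0\in\cD$, the solution of \eqref{eq:DG} blows up in finite time.
\end{thm}

The main content is the range $1\le a<a_*$. There the condition $\om_0'(0)\neq0$ cannot be dropped.

\begin{cor}
Let $1\le a<a_*$. Suppose that $\om_0\in C_c^\infty(\R)$ is odd, negative on some interval $(0,R)$, and zero on $[R,\infty)$. Then the solution of \eqref{eq:DG} blows up in finite time if and only if $\om_0'(0)\ne0$.
\end{cor}

Indeed, by \cite{HQS} such a datum gives a global smooth solution whenever $a\ge1$ and $\om_0'(0)=0$.

\begin{remark}
The value $3/2$ is the natural end of Theorem \ref{thm:ss}. At $a=3/2$ the class of profiles that we use shrinks to the explicit profile above, which does not blow up, and the branch of \cite{HQS} decays for $a$ slightly above $3/2$. One may conjecture that for data in $\cD$ without further zeros inside the support, blowup occurs exactly when $a<3/2$. We do not prove this. We treat all data only for $a<a_*$, where we do not identify the form of the singularity, and we do not exclude blowup for $a\ge3/2$. We also make no claim that the blowup in Theorem \ref{thm:ss} is stable under all small perturbations.
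\end{remark}

\subsection{The method of analysis}
We use the dynamic rescaling framework of \cite{CHH}. As in \cite{HQWW}, we find the profile $\bar W=yf(y^2)$ by a fixed point argument. The construction in \cite{HQWW} uses the convexity of $f$, which fails for the profile $f=\sqrt{1-s}$ at $a=3/2$. We replace it by the condition
\begin{equation}\label{eq:cone}
\frac12\le-(1-s)\frac{f'(s)}{f(s)}\le\frac{2-a}{2(a-1)} .
\end{equation}
The main new step is that the profile equation preserves \eqref{eq:cone}. The lower bound then forces the amplitude to grow. To pass from the profile to smooth data, we follow the strategy of \cite{HL}: the outgoing flow gives damping, the nonlocal terms are compact, and finitely many unstable directions are removed by a topological argument. Our profiles need not be Lipschitz at the edge of the support, so we give this step in full.

The proof of Theorem \ref{thm:all} is independent of the profiles. It has two known ingredients. The reciprocal of the vorticity was proposed as a tool in \cite[Section 5]{EJ}, and the conserved density $|\om|^{-a}$ was used in \cite{HQS2} to prove blowup on the circle for $0<a<1$. Positivity of weighted quadratic forms of the Hilbert transform by the Mellin transform goes back to \cite{CCF}; see \cite{Chen,HQS} for \eqref{eq:DG}. For $a\ge1$ the integral of $|\om|^{-a}$ diverges at the origin. We combine it with a second divergent integral into one functional that is bounded from below, and we evaluate this functional in a frame that expands more slowly than the flow.

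\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:outline} introduces the rescaled equation. We construct the profiles in Section \ref{sec:profile}, and prove Theorems \ref{thm:ss} and \ref{thm:all} in Sections \ref{sec:stab} and \ref{sec:all}. The Appendix collects some facts on the Hilbert transform and on compact operators.

\medskip
\noindent\textbf{Notations.}
We set $Hh(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{h(y)}{x-y}dy$. All vorticities are odd, and we mostly work on the positive half line. We write $A\les B$ for $A\le CB$, and $A\asymp B$ if also $B\les A$. Constants may depend on $a$ in Sections \ref{sec:profile} and \ref{sec:stab}. A bar marks the profile and a tilde marks a perturbation.

\section{Outline of the strategy and the dynamic rescaling formulation}\label{sec:outline}

We use the standard local theory for \eqref{eq:DG}; see \cite{OSW,EJ}. A datum in $C_c^\infty$ has a unique smooth solution, which depends continuously on the datum in $H^k$, $k\ge2$, and continues as long as $\int\|u_x\|_\infty dt$ is finite. Along the flow $\partial_t\Xi=au(\Xi,t)$, $\Xi(\alpha,0)=\alpha$, we have $\om(\Xi,t)=\om_0(\alpha)\exp\int_0^tu_x(\Xi,s)\,ds$. Hence oddness, sign and compact support persist.

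Put $w=-\om$. Then $u_x=-Hw$, and for $x>0$
\begin{equation}\label{eq:K}
u(x)=\cK w(x):=\frac1\pi\int_0^\infty\log\Big|\frac{x+r}{x-r}\Big|\,w(r)\,dr,\qquad
\log\Big|\frac{x+r}{x-r}\Big|\ge2\min\Big(\frac xr,\frac rx\Big).
\end{equation}
The slope $m(t)=w_x(0,t)$ satisfies $m'=(1-a)u_x(0,t)\,m$. Suppose that $m>0$. Given a positive $C^1$ function $L(t)$, define
\[
B=mL,\qquad \frac{d\tau}{dt}=B,\qquad w(x,t)=B\,W(x/L,\tau),\qquad
c=\frac{d\log L}{d\tau},\qquad b=\frac{d\log B}{d\tau}.
\]
With $U=\cK W$, the equation becomes
\begin{equation}\label{eq:dyn}
W_\tau+VW_y=(U_y-b)W,\qquad V=aU-cy,\qquad b=c-(a-1)U_y(0),\qquad W_y(0)=1.
\end{equation}
In the notation of \cite{CHH}, $c_l=-c$ and $c_\om=-b$. We will often use
\begin{equation}\label{eq:rel}
U_y-b-V_y=(a-1)\big(U_y(0)-U_y\big).
\end{equation}

Since $t=\int d\tau/B$, exponential growth of $B$ in $\tau$ means blowup in finite time. So in both theorems we must show that the expansion rate $c$ exceeds $(a-1)U_y(0)$. For Theorem \ref{thm:ss} we let $L$ move with the flow, so that $c=aU(1)$, and we find a steady state with $b>0$. For Theorem \ref{thm:all} we choose a slower frame and compare the time integrals of $c$ and $U_y(0)$.

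\section{Self-Similar Profiles for $1<a<3/2$}\label{sec:profile}

\begin{prop}\label{prop:profile}
Let $1<a<3/2$. Equation \eqref{eq:dyn} with $c=aU(1)$ has an odd steady state $\bar W\in H^1(\R)$, supported in $[-1,1]$, positive on $(0,1)$ and smooth in $(-1,1)$, such that
\begin{enumerate}
\item[(a)] $\bar W_y=1+O(y^2)$ near $0$, $|\bar W_y|\les(1-y)^{-1/2}$ on $(0,1)$, and $(1-y)\bar W_{yy}\in L^2(0,1)$;
\item[(b)] $\bar V\asymp y(1-y)$ on $(0,1)$, and $\bar U_y(1)-\bar b=p\,\bar V_y(1)$ for some $p>1/2$;
\item[(c)] $\bar c>\bar b>0$.
\end{enumerate}
\end{prop}

We omit the bars in this section, and set
\[
\theta=\frac{a-1}2,\qquad M=\frac1{2(a-1)}>1,\qquad p_a=M-\frac12=\frac{2-a}{2(a-1)} .
\]
Note that $ap_a=M-\theta$.

\subsection{The fixed point formulation}
Let $\cP=\{P\in L^2(0,1):\ 1/2\le P\le p_a\}$. For $P\in\cP$ define
\[
f(s)=\exp\Big(-\int_0^s\frac{P(\sigma)}{1-\sigma}\,d\sigma\Big),\qquad W(y)=yf(y^2)\mathbf 1_{|y|<1}.
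\]
Throughout this section $z=1-\sigma$. Since
\[
\int_0^{\min(s,t)}\frac{d\sigma}{\sqrt{(s-\sigma)(t-\sigma)}}=\log\Big|\frac{\sqrt s+\sqrt t}{\sqrt s-\sqrt t}\Big|,
\]
the operator $\cK$ factors into two Abel integrals. For $0\le y\le1$ we get $U(y)=yg(y^2)$, where
\begin{gather}
g(s)=\int_0^1\Phi(s\alpha)\,d\nu(\alpha),\qquad d\nu=\frac{d\alpha}{2\sqrt{1-\alpha}},\label{eq:g}\\
\Phi(\sigma)=\frac1\pi\int_\sigma^1\frac{f(t)\,dt}{\sqrt{t-\sigma}}=\frac{\sqrt z}\pi\int_0^1\frac{f(1-\beta z)}{\sqrt{1-\beta}}\,d\beta.\label{eq:Phi}
\end{gather}
The function $f(\sigma)/z^{1/2}$ is nonincreasing in $\sigma$, and $f(\sigma)/z^{p_a}$ is nondecreasing. By \eqref{eq:Phi}, $\Phi/z$ is nonincreasing and $\Phi/z^M$ is nondecreasing. Thus $\Phi$ is Lipschitz, $\Phi(1)=0$, and $\phi=-\Phi'$ satisfies
\begin{equation}\label{eq:coneP}
\Phi\le z\phi\le M\Phi .
\end{equation}
Also $\Phi(0)\asymp1$ uniformly in $P\in\cP$. Introduce
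\[
\gamma(s)=-g'(s),\qquad \gamma_-(s)=\frac{g(0)-g(s)}s,\qquad \gamma_+(s)=\frac{g(s)-g(1)}{1-s}.
\]
These functions are nonnegative and bounded by $M\Phi(0)$. With $\rho=\sqrt{(1-\sigma/s)_+}$, formula \eqref{eq:g} gives
\begin{equation}\label{eq:kernels}
\gamma=\int_0^1\Gamma\phi\,d\sigma,\quad \gamma_-=\int_0^1\frac\rho s\,\phi\,d\sigma,\quad \gamma_+=\int_0^1R\phi\,d\sigma,\qquad
\Gamma=\frac{\sigma\mathbf 1_{\sigma<s}}{2s^2\rho},\quad R=\frac{\sqrt z-\rho}{1-s}.
\end{equation}
In particular, $\gamma$ is continuous on $(0,1]$, and we set $\gamma_+(1)=\gamma(1)$.

With $c=ag(1)$ and $b=c-(a-1)g(0)$, we have $V=ay(1-y^2)\gamma_+(y^2)$. The steady equation $VW_y=(U_y-b)W$ reads
\[
2as\,(g-g(1))\frac{f'}f=2sg'+(a-1)(g(0)-g),
\]
that is,
\begin{equation}\label{eq:T}
P=\cT P:=\frac{\gamma-\theta\gamma_-}{a\gamma_+}.
\end{equation}

\subsection{Invariance of $\cP$}

\begin{lem}\label{lem:upper}
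We have $\gamma_+\gtrsim1$ uniformly in $P\in\cP$, and $\cT P\le p_a$.
\end{lem}

\begin{proof}
Let $k=\Phi/z$ and $\kappa(s)=\int\alpha k(s\alpha)\,d\nu(\alpha)$. Since $k$ is nonincreasing,
\[
\Phi(0)-\Phi(s\alpha)\ge s\alpha\,k(s\alpha),\qquad \Phi(s\alpha)-\Phi(\alpha)\ge(1-s)\alpha\,k(s\alpha).
\]
Hence $\gamma_\pm\ge\kappa$. Moreover, $k(s\alpha)\ge\Phi(0)(1-\alpha)^{M-1}$, so $\kappa\gtrsim1$. By \eqref{eq:coneP},
\[
\gamma=\int\alpha\phi(s\alpha)\,d\nu\le M\kappa=(\theta+ap_a)\kappa\le\theta\gamma_-+ap_a\gamma_+.\qedhere
\]
\end{proof}

The lower bound is more delicate, because the relevant kernel changes sign.

\begin{lem}\label{lem:lower}
We have $\cT P\ge1/2$.
\end{lem}

\begin{proof}
Fix $s\in(0,1)$. By \eqref{eq:kernels} we must show that $\int_0^1K_a\phi\,d\sigma\ge0$, where
\[
K_a=\Gamma-\frac{a-1}2\,\frac\rho s-\frac a2R .
\]
This kernel is affine and nonincreasing in $a$. Therefore
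\begin{equation}\label{eq:Ka}
K_a\ge K_{3/2},\qquad K_a=\Big(1-\frac1M\Big)K_1+\frac1MK_{3/2}.
\end{equation}
Consider the function
\[
v(\sigma)=\frac{\sigma\rho}{2sz}-\frac R2 .
\]
It is absolutely continuous on $[0,1]$ and vanishes at both ends. We claim that
\begin{equation}\label{eq:v}
K_1\ge v,\qquad K_{3/2}=-(zv)_\sigma=v-zv_\sigma .
\end{equation}
For $\sigma>s$ we have $K_1=v=-\sqrt z/(2(1-s))$, and both assertions are immediate. For $\sigma<s$ we have $z=1-s+s\rho^2$, so
\[
K_1-v=\frac{\sigma(1-s)}{2s^2\rho z}\ge0 .
\]
Using also $\sigma/s=1-\rho^2$ and $\rho_\sigma=-1/(2s\rho)$, we compute
\[
\Big(\frac{\sigma\rho}{2s}\Big)_\sigma=\frac{3\rho^2-1}{4s\rho},\qquad
\Big(\frac{zR}2\Big)_\sigma=\frac1{4s\rho}-\frac34R,\qquad
K_{3/2}=\frac{2-3\rho^2}{4s\rho}-\frac34R .
\]
This proves \eqref{eq:v}.

From \eqref{eq:Ka} and \eqref{eq:v} we obtain the two inequalities
\[
K_a-v\ge-zv_\sigma,\qquad K_a-v\ge-zv_\sigma/M .
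\]
Where $v_\sigma<0$, we use the first one and $z\phi\ge\Phi$. Where $v_\sigma\ge0$, we use the second one and $z\phi\le M\Phi$. In both cases $(K_a-v)\phi+v_\sigma\Phi\ge0$. An integration by parts now yields
\[
\int_0^1K_a\phi\,d\sigma=\int_0^1\big[(K_a-v)\phi+v_\sigma\Phi\big]\,d\sigma\ge0.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:profile}}

\subsubsection*{Existence}
The set $\cP$ is convex, and it is compact and metrizable in the weak topology of $L^2$. By the two lemmas, $\cT$ maps $\cP$ into itself. Suppose that $P_n\rightharpoonup P$. Then the corresponding $f_n,\Phi_n,g_n$ and $\gamma_{\pm,n}$ converge pointwise and boundedly. The functions $\gamma_n=-g_n'$ are uniformly bounded, so they converge weakly. Since $\gamma_{+,n}\gtrsim1$, we get $\cT P_n\rightharpoonup\cT P$. The Schauder--Tychonoff theorem gives a fixed point $P$. By \eqref{eq:T} it is continuous on $(0,1]$, and we put $p=P(1)$.

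\subsubsection*{The exponent at the edge}
Let $v=\sigma/(4\sqrt z)$, so that $v_\sigma=(2-\sigma)/(8z^{3/2})>0$. By \eqref{eq:kernels} at $s=1$,
\[
a\gamma(1)\Big(p-\frac12\Big)=\int_0^1\frac{a\sigma-2(a-1)}{4\sqrt z}\,\phi\,d\sigma
=\int_0^1\Big(v-\frac{zv_\sigma}M\Big)\phi\,d\sigma=\int_0^1v_\sigma\Big(\Phi-\frac{z\phi}M\Big)d\sigma .
\]
If $p=1/2$, then \eqref{eq:coneP} forces $\Phi/z^M$ to be constant. Since $f/z^{p_a}$ is monotone, \eqref{eq:Phi} then shows that it is constant too. This means $P\equiv p_a>1/2$, a contradiction. Hence $p>1/2$.

\subsubsection*{Proof of (a) and (b)}
We have $|f'|\le p_af/(1-s)$ and $f\le\sqrt{1-s}$, and $f\les(1-s)^{p'}$ for some $p'>1/2$. This gives $W\in H^1(\R)$ and the first two assertions in (a). In particular, $U_y=-HW\in H^1(\R)$. Since $\gamma_+\asymp1$, we have $V\asymp y(1-y)$. Letting $y\to1$ in
\[
U_y-b=V\Big(\frac1y-\frac{2yP(y^2)}{1-y^2}\Big)
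\]
completes the proof of (b). Differentiating the equation and using \eqref{eq:rel}, we find
\[
VW_{yy}=(a-1)(U_y(0)-U_y)W_y+U_{yy}W .
\]
By the Hardy inequality, the right side divided by $y$ lies in $L^2(0,1)$. This completes (a).

For interior smoothness, suppose that $W\in H^k_{loc}(-1,1)$, $k\ge1$. Then $U\in H^{k+1}_{loc}$, and $V/y\in H^k_{loc}$ is positive. The function $F=W/y$ satisfies $yF_y=JF$, where $J=(U_y-b)/(V/y)-1$ lies in $H^k_{loc}$ and vanishes at $0$. Hence $\log F\in H^k_{loc}$, and $W_y=(1+J)F\in H^k_{loc}$. Induction gives $W\in C^\infty(-1,1)$.

\subsubsection*{Proof of (c)}
Clearly $c-b=(a-1)g(0)>0$. To see that $b>0$, we compare $W$ with $W_0=y\sqrt{1-y^2}$. For this function $\Phi=z/2$, so $U_0=y/2-y^3/3$ on $[0,1]$. Set
\[
h=W/W_0,\qquad G=U/y,\qquad d\mu=yW_0\,dy,\qquad \mu([0,1])=\pi/16 .
\]
Both $h$ and $G$ are nonincreasing. Moreover, $h(0)=1$ and $h(1^-)=0$, because $p>1/2$. Multiply the steady equation by $y$ and integrate. Since $\int_0^1yU_yW\,dy=0$ by Lemma \ref{lem:H}(a), we obtain
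\[
b\int_0^1yW\,dy=a\int_0^1UW\,dy-2c\int_0^1yW\,dy=a\int(G-2G(1))\,h\,d\mu .
\]
By Chebyshev's integral inequality for two monotone functions, it suffices to show that $\int(G-2G(1))\,d\mu>0$. The symmetry of $\cK$ gives $\int G\,d\mu=\int_0^1WU_0\,dy$. Evaluating $G(1)$ by \eqref{eq:K}, we get
\[
\int(G-2G(1))\,d\mu=\int h\ell\,d\mu,\qquad \ell(y)=\frac12-\frac{y^2}3-\frac1{8y}\log\frac{1+y}{1-y}.
\]
The same identity for $W=W_0$ shows that $\int\ell\,d\mu=\int(\frac16-\frac{y^2}3)\,d\mu=0$. Finally, $\ell$ is strictly decreasing, while $h$ is nonincreasing and not constant. A second use of Chebyshev's inequality gives $\int h\ell\,d\mu>0$. \qed

\section{Finite Time Self-Similar Blowup for $1<a<3/2$}\label{sec:stab}

In this section we prove Theorem \ref{thm:ss}. We consider smooth odd data $w_0$ supported in $[-1,1]$ with $w_0'(0)=1$, and take $L(t)=\Xi(1,t)$. Then $c=aU(1)$, and $W$ remains supported in $[-1,1]$.

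\subsection{The linearized operator}
Write $W=\bar W+\eta$ and
\[
\td U=\cK\eta,\qquad \td V=a\big(\td U-y\td U(1)\big),\qquad \td b=a\td U(1)-(a-1)\td U_y(0).
\]
Then $\eta_\tau=\cL\eta+N(\eta)$, where $\cL=-\bar V\partial_y+\cB$ and
\[
\cB\eta=(\bar U_y-\bar b)\eta+(\td U_y-\td b)\bar W-\td V\bar W_y,\qquad N(\eta)=(\td U_y-\td b)\eta-\td V\eta_y .
\]
Let $X$ be the Hilbert space of odd $\eta\in H^1(\R)$ supported in $[-1,1]$ with $\zeta:=\eta_y/y\in L^2$. Let $Y$ be the space of odd $\eta$ supported in $[-1,1]$ with $\eta/y\in L^2$. We use the norms
\[
\|\eta\|^2=\int_0^1\zeta^2e^{-\lambda y}dy,\qquad \|\eta\|_Y^2=\int_0^1\frac{\eta^2}{y^2}\,dy,
\]
where $\lambda>0$ is fixed below.

Lemma \ref{lem:H}(a) gives $\td U_{yy}=-yH\zeta$. By the Hardy inequality, each of the functions
\begin{equation}\label{eq:compact}
\frac\eta y,\qquad \td U_y,\qquad \frac{\td U_y-\td U_y(0)}y,\qquad \frac{\td V}{y(1-y)}
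\end{equation}
is bounded in $H^1(0,1)$ by $C\|\eta\|$. So these define compact maps from $X$ to $C[0,1]$. In particular, $X$ embeds compactly in $Y$. Using \eqref{eq:rel}, we compute
\begin{gather*}
\frac{(\cB\eta)_y}y=(\bar U_y-\bar b)\zeta-\bar WH\zeta+\cC\eta,\\
\cC\eta=\bar U_{yy}\frac\eta y+(a-1)\frac{\td U_y(0)-\td U_y}y\,\bar W_y-\frac{\td V}{y(1-y)}(1-y)\bar W_{yy}.
\end{gather*}
By \eqref{eq:compact} and Proposition \ref{prop:profile}(a), the map $\cC:X\to L^2(0,1)$ is compact, and $\cB\eta$ vanishes at $y=1$. Hence $\cB$ is bounded on $X$. It is also bounded on $Y$, because $|\td U_y(0)|+\|\td U\|_{H^1(0,1)}\les\|\eta\|_Y$, and $\bar W_y$ is square integrable and bounded near $0$.

The field $\bar V$ is $C^1$ and vanishes at $0$ and $1$, so transport by $\bar V$ is a strongly continuous group on $X$ and on $Y$. By bounded perturbation, $\cL$ generates a strongly continuous group $e^{\tau\cL}$ on both spaces. Finally, \eqref{eq:compact} gives
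\begin{equation}\label{eq:N}
\|N(\eta)\|_Y\les\|\eta\|^2 .
\end{equation}

\subsection{The weighted $H^1$ estimate}

\begin{lem}\label{lem:energy}
There are $\lambda,\delta,\e_0,C>0$ such that
\begin{equation}\label{eq:energy}
\frac12\frac d{d\tau}\|\eta\|^2\le-\delta\|\eta\|^2+C\|\eta\|_Y^2 .
\end{equation}
This holds for $\eta=e^{\tau\cL}\eta_0$ with $\eta_0$ in the domain of $\cL$ on $X$. It also holds for $\eta=W-\bar W$, where $W$ is a smooth solution as above, whenever $\|\eta\|\le\e_0$.
\end{lem}

\begin{proof}
In the nonlinear case, with $U=\bar U+\td U$ and $V=\bar V+\td V$,
\[
\zeta_\tau+V\zeta_y=\Big[(a-1)(U_y(0)-U_y)-\frac Vy\Big]\zeta-\bar WH\zeta+\cC\eta+\td U_{yy}\frac\eta y .
\]
In the linear case $U,V$ are replaced by $\bar U,\bar V$, and the last term is absent. In both cases $y(1-y)\zeta_y\in L^2$, by Proposition \ref{prop:profile}(a) or by the definition of the domain. Since $|V|\les y(1-y)$, the function $V\zeta^2$ lies in $W^{1,1}(0,1)$ and vanishes at both ends. We may therefore multiply by $\zeta e^{-\lambda y}$ and integrate by parts. By \eqref{eq:compact},
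\[
\frac12\frac d{d\tau}\|\eta\|^2\le\int_0^1\Lambda\,\zeta^2e^{-\lambda y}dy+\int_0^1(\cC\eta-\bar WH\zeta)\,\zeta e^{-\lambda y}dy+C\|\eta\|^3,
\]
with no cubic term in the linear case. Here
\[
\Lambda=\frac{\bar V_y}2-\frac{\lambda\bar V}2+(a-1)(\bar U_y(0)-\bar U_y)-\frac{\bar V}y
\]
is continuous on $[0,1]$. By \eqref{eq:rel} and Proposition \ref{prop:profile}(b),
\[
\Lambda(0)=-\tfrac12\bar V_y(0)<0,\qquad \Lambda(1)=\big(p-\tfrac12\big)\bar V_y(1)<0 .
\]
Since $\bar V>0$ in $(0,1)$, we can fix $\lambda$ so large that $\Lambda\le-3\delta$ for some $\delta>0$.

With $\beta=e^{-\lambda|y|}\bar W$, we have $\int_0^1\beta\zeta H\zeta=\frac14\int_\R\zeta[\beta,H]\zeta$. The commutator is compact by Lemma \ref{lem:H}(b), and so is $\cC$. By Lemma \ref{lem:ehrling}, the second integral above is at most $\delta\|\eta\|^2+C\|\eta\|_Y^2$. Choosing $\e_0$ small finishes the proof.
\end{proof}

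Let $\cM$ be the set of $\eta\in X$ such that $\bar W+\eta\in C^\infty(\R)$. For small $\eta_0\in\cM$, \eqref{eq:energy} gives $\|\eta(\tau)\|\les\|\eta_0\|$ for $0\le\tau\le1$, as long as the solution exists. Then $B$, $1/B$ and $\int\|u_x\|_\infty dt=\int\|U_y\|_\infty d\tau$ stay bounded, so the solution does exist up to $\tau=1$. Define
\[
\cF\eta_0=\eta(1)\in\cM,\qquad S=e^{\cL},\qquad \cR=\cF-S .
\]
Duhamel's formula in $Y$ and \eqref{eq:N} give $\|\eta(\tau)-e^{\tau\cL}\eta_0\|_Y\les\|\eta_0\|^2$ for $\tau\le1$. We integrate \eqref{eq:energy} and put $\vartheta=e^{-\delta/2}<1$. For all $\eta\in X$ in the first inequality below, and for small $\eta\in\cM$ in the others, we obtain
\begin{gather}
\|S\eta\|\le\vartheta\|\eta\|+C\|\eta\|_Y,\qquad \|\cF\eta\|\le\vartheta\|\eta\|+C\|\eta\|_Y,\label{eq:LY}\\
\|\cR\eta\|\les\|\eta\|,\qquad \|\cR\eta\|_Y\les\|\eta\|^2.\label{eq:R}
\end{gather}

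\subsection{Selection of the initial data}
By \eqref{eq:LY} and Lemma \ref{lem:hennion}, the spectrum of $S$ outside the closed disk of radius $\vartheta$ consists of isolated eigenvalues of finite multiplicity. Choose $\varrho\in(\vartheta,1)$ such that the circle of radius $\varrho$ misses the spectrum. Let $\Pi$ be the spectral projection for the exterior of this circle. Then $X_u=\Pi X$ is finite dimensional, and for some $\kappa<1$
\[
\|S^k(1-\Pi)\|\les(\kappa\varrho)^k,\qquad \|S^{-k}\Pi\|\les(\kappa/\varrho)^k,\qquad k\ge0 .
\]
For small $\e>0$, define
\[
\mu_k(\e)=\sup_{\eta\in\cM,\ 0<\|\eta\|\le2\e}\frac{\varrho^{-k}\|S^k(1-\Pi)\cR\eta\|_Y+\varrho^k\|S^{-k-1}\Pi\cR\eta\|}{\|\eta\|}.
\]
By \eqref{eq:R}, $\mu_k\les\kappa^k$. The maps $S^k(1-\Pi):X\to Y$ and $S^{-k-1}\Pi:X\to X$ are compact. So \eqref{eq:R} and Lemma \ref{lem:ehrling} show that $\mu_k(\e)\to0$ as $\e\to0$, for each $k$. Therefore $\mu(\e):=\sum_k\mu_k(\e)\to0$.

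Odd extensions of functions in $C_c^\infty(0,1)$ are dense in $X$. We can thus fix a linear map $E$ from $X_u$ into such functions with $\Pi E=I$. Since $\bar W\in H^1_0(-1,1)$, there is an even cutoff $\chi\in C_c^\infty(-1,1)$, $0\le\chi\le1$, equal to $1$ near $0$ and on the supports of all $Ez$, such that $\xi=(\chi-1)\bar W$ satisfies $\|\xi\|\le\e^2$. We take
\[
\eta_0=\xi+Ez\in\cM,\qquad z\in X_u,\qquad \|z\|\le r_\e:=\|\Pi\|\e^2+2\e\mu(\e)=o(\e).
\]
For small $\e$, the datum $\om_0=-(\chi\bar W+Ez)$ belongs to $\cD$, because $\bar W$ has a positive lower bound on the supports of the $Ez$ in $(0,1)$.

Set $\eta_{j+1}=\cF\eta_j$ as long as $\|\eta_j\|\le2\e\varrho^j$. Fix a continuous function $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let
\[
\psi_j=\prod_{i\le j}\psi\big(\|\eta_i\|/(\e\varrho^i)\big),
\]
with $\psi_j=0$ once the iteration has stopped. The data $\chi\bar W+Ez$ form a finite dimensional family of smooth functions. By continuous dependence in $H^3$, each term $\psi_j\cR\eta_j\in X$ is continuous in $z$. Hence
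\[
z\longmapsto-\Pi\xi-\sum_{j\ge0}\psi_jS^{-j-1}\Pi\cR\eta_j
\]
is a continuous map of the ball $\|z\|\le r_\e$ into itself. By Brouwer's theorem it has a fixed point, which we use from now on. Thus
\begin{equation}\label{eq:select}
\Pi\eta_0=-\sum_{j\ge0}\psi_jS^{-j-1}\Pi\cR\eta_j .
\end{equation}

We claim that $\|\eta_n\|\le\e\varrho^n$ for all $n$, if $\e$ is small. This holds for $n=0$, since $\|\eta_0\|=o(\e)$. Suppose that it holds up to $n$. Then $\psi_j=1$ for $j\le n$, and
\[
\eta_n=S^n\eta_0+\sum_{j<n}S^{n-1-j}\cR\eta_j .
\]
Using \eqref{eq:select} for the unstable part, we get
\begin{gather*}
\|\Pi\eta_n\|=\Big\|\sum_{j\ge n}\psi_jS^{n-1-j}\Pi\cR\eta_j\Big\|\le2\e\mu(\e)\varrho^n,\\
\|(1-\Pi)\eta_n\|_Y\le C\varrho^n\|\eta_0\|+\e\mu(\e)\varrho^{n-1}.
\end{gather*}
So $\|\eta_n\|_Y\le o(\e)\varrho^n$, uniformly in $n$. Now \eqref{eq:LY} gives
\[
\|\eta_{n+1}\|\le(\vartheta+o(1))\,\e\varrho^n\le\e\varrho^{n+1},
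\]
and the claim follows.

\subsection{Convergence to the self-similar solution}
We have shown that the rescaled solution exists for all $\tau\ge0$ and that $\|\eta(\tau)\|\les\varrho^\tau$. Consequently $|b-\bar b|+|c-\bar c|\les\varrho^\tau$, and both $Be^{-\bar b\tau}$ and $Le^{-\bar c\tau}$ have positive finite limits. Since $\bar b>0$, the time $T=\int_0^\infty d\tau/B$ is finite, and $(T-t)B\to1/\bar b$. The remaining assertions of Theorem \ref{thm:ss} follow from $T-t\asymp e^{-\bar b\tau}$ and $\|\eta\|_{H^1}\les\|\eta\|$. In particular, $\|\om(t)\|_\infty\asymp(T-t)^{-1}$. \qed

\section{Finite Time Blowup for All Data in $\cD$}\label{sec:all}

We now prove Theorem \ref{thm:all}. For $a\le0$, blowup is known for odd $C_c^\infty$ data with $H\om_0(0)>0$, and hence for all of $\cD$; see \cite{CLM,CC} and \cite[Section 6]{CHH}. Let $a>0$, and suppose for contradiction that some $\om_0\in\cD$ gives a global smooth solution. Fix $L_0>0$ such that $w_0>0$ on $(0,L_0]$. Then $w(\cdot,t)>0$ on $(0,\Xi(L_0,t)]$.

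\subsection{The case $0<a<1$}
Here we adapt the argument of \cite{HQS2} to the line. Let $L=\Xi(L_0,t)$. Since $(w^{-a})_t+a(uw^{-a})_x=0$, the integral $I=\int_0^Lw^{-a}dx$ is conserved. It is finite because $a<1$ and $w_0'(0)>0$. By H\"older's inequality,
\[
\int_0^Lx^{\frac a{1+a}}dx\le\Big(\int_0^Lxw\,dx\Big)^{\frac a{1+a}}I^{\frac1{1+a}}.
\]
Together with \eqref{eq:K}, this gives
\[
L'=au(L)\ge\frac{2a}{\pi L}\int_0^Lxw\,dx\ge C(a)I^{-1/a}L^{1+1/a},\qquad C(a)>0 .
\]
So $L$ becomes infinite in finite time, a contradiction.

\subsection{The choice of the frame for $a\ge1$}
Let $1\le a\le3/2$. From now on all constants are absolute, unless we say otherwise. Define $L$ by
\[
L'=\frac a\pi\int_0^\infty\min\Big(\frac xL,\frac Lx\Big)w(x,t)\,dx,\qquad L(0)=L_0 .
\]
By \eqref{eq:K}, $0\le L'\le au(L)$. Hence $L_0\le L\le\Xi(L_0,t)$ for all $t$, and the rescaled solution satisfies $W>0$ on $(0,1]$. Put
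\[
A=U_y(0)=\frac2\pi\int_0^\infty\frac Wy\,dy,\qquad Q=\frac2\pi\int_0^\infty\min\Big(y,\frac1y\Big)W\,dy,\qquad \nu=V_y(0)=aA-c .
\]
Then $c=aQ/2$ and $Q\le A$. By \eqref{eq:K}, $U\ge Qy$ on $[0,1]$. Therefore
\begin{equation}\label{eq:frame}
V\ge\frac a2Qy\quad\text{on }[0,1],\qquad 0\le\nu\le\frac32A .
\end{equation}

\subsection{The Lyapunov functional}
Let $F=W/y=1+O(y^2)$, and define
\[
\Psi=\int_0^1\Big[F+\frac{1-y}aF^{-a}-1-\frac1a\Big]\frac{dy}{y^a}+\int_1^\infty F\,\frac{dy}{y^a}.
\]
The first integral converges, since the bracket is $O(y)$. By the weighted AM--GM inequality,
\[
F+\frac{1-y}aF^{-a}\ge\Big(1+\frac1a\Big)(1-y)^{\frac1{1+a}}\ge\Big(1+\frac1a\Big)(1-y).
\]
It follows that
\begin{equation}\label{eq:below}
\Psi\ge-\frac{1+1/a}{2-a}\ge-4 .
\end{equation}

\begin{lem}\label{lem:Psi}
Let $Z=U_y-A-a(U/y-A)$ and $D=-\int_0^\infty ZWy^{-1-a}dy$. Then
\begin{equation}\label{eq:Psi}
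\frac{d\Psi}{d\tau}=\nu\Big[1+\frac1a-(a-1)\Psi\Big]-(1+a)D-\frac1a\int_0^1VW^{-a}dy .
\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{eq:dyn} gives the two balance laws
\begin{align*}
(W^{-a})_\tau+(VW^{-a})_y&=-(a-1)\nu\,W^{-a},&&0<y\le1,\\
(Wy^{-1-a})_\tau+(VWy^{-1-a})_y&=\big[(1+a)Z-(a-1)\nu\big]Wy^{-1-a},&&y>0 .
\end{align*}
Let $\Psi_\e$ be the part of $\Psi$ that comes from $y>\e$. Multiply the first law by $(1-y)/a$ and integrate over $(\e,1)$. Integrate the second over $(\e,\infty)$, and add. The only boundary term is the flux at $y=\e$, which equals $(1+\frac1a)\nu\e^{1-a}+O(\e^{2-a})$. The terms containing $(a-1)\nu$ add up to
\[
-(a-1)\nu\Big[\Psi_\e+\Big(1+\frac1a\Big)\int_\e^1\frac{dy}{y^a}\Big]=-(a-1)\nu\Psi_\e-\Big(1+\frac1a\Big)\nu(\e^{1-a}-1).
\]
The terms in $\e^{1-a}$ cancel. The errors are locally uniform in $\tau$, so letting $\e\to0$ gives \eqref{eq:Psi}.
\end{proof}

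\subsection{Estimates of the dissipative terms}
The term $D$ controls the part of $A$ that comes from small scales.

\begin{lem}\label{lem:D}
We have $D\ge0$, and $A\le C\sqrt{rD}+r^{-2}Q$ for all $0<r\le1$.
\end{lem}

\begin{proof}
Let $\widehat W(z)=\int_0^\infty Wy^{-z-1}dy$ with $z=a/2+i\xi$. By Lemma \ref{lem:H}(c), the map $W\mapsto-Z$ has the Mellin multiplier $n(z)=\cot(\pi z/2)\big(1-\frac a{z+1}\big)$. A direct computation gives
\[
\operatorname{Re}n=\frac{(1-a^2/4+\xi^2)\sin(\pi a/2)+a\xi\sinh\pi\xi}{\big((1+a/2)^2+\xi^2\big)\big(\cosh\pi\xi-\cos(\pi a/2)\big)}\gtrsim\frac1{1+|\xi|},
\]
uniformly for $1\le a\le3/2$. By Plancherel's theorem, $D\gtrsim\int|\widehat W|^2(1+|\xi|)^{-1}d\xi$.

Fix a smooth cutoff $\chi\ge0$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The function $\check\chi(z)=\int_0^\infty\chi\,y^{z-1}dy$ decays rapidly in $\xi$, uniformly in $a$. By Mellin inversion and the Cauchy--Schwarz inequality,
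\[
\int_0^r\frac Wy\,dy\le\int_0^\infty\chi\Big(\frac yr\Big)\frac Wy\,dy=\frac1{2\pi}\int_\R\widehat W(z)\,r^z\check\chi(z)\,d\xi\les\sqrt{rD}.
\]
For $y\ge r$ we use $1/y\le r^{-2}\min(y,1/y)$.
\end{proof}

The last term in \eqref{eq:Psi} prevents the solution from being small on $[0,1]$.

\begin{lem}\label{lem:flux}
We have $\displaystyle\frac1a\int_0^1VW^{-a}dy\ge\frac1{24}-\frac Q2$.
\end{lem}

\begin{proof}
Let $J=\int_0^1yW^{-a}dy$. By \eqref{eq:frame}, the left side is at least $QJ/2$. We may assume that $Q\le1$. H\"older's inequality gives
\[
\frac12=\int_0^1y\,dy\le\Big(\frac\pi2Q\Big)^{\frac a{1+a}}J^{\frac1{1+a}}.
\]
Hence $QJ\ge Q^aJ\ge\frac12\pi^{-a}\ge\frac1{12}$.
\end{proof}

\subsection{Finite time blowup}
By \eqref{eq:frame} and \eqref{eq:below}, the first term on the right of \eqref{eq:Psi} is at most $6A$. With Lemma \ref{lem:flux}, this yields
\[
\frac{d\Psi}{d\tau}\le6A-2D+\frac Q2-\frac1{24}.
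\]
By Lemma \ref{lem:D}, there is an absolute $r\in(0,1]$ such that $7A\le2D+\frac1{48}+7r^{-2}Q$. Setting $C_0=7r^{-2}+\frac12$, we arrive at
\[
\frac{d\Psi}{d\tau}+A+\frac1{48}\le C_0Q .
\]
We integrate and use \eqref{eq:below}:
\[
C_0\int_0^\tau Q\ge\int_0^\tau A+\frac\tau{48}-\Psi(0)-4 .
\]
Now let $a_*=1+1/(2C_0)\le3/2$, and suppose that $1\le a<a_*$. Since $b=aQ/2-(a-1)A$,
\[
\log\frac{B(\tau)}{B(0)}\ge(a_*-a)\int_0^\tau A+\frac\tau{96C_0}-\frac{\Psi(0)+4}{2C_0}.
\]
As $A\ge0$, the physical time $t=\int_0^\tau d\tau'/B$ is bounded by a constant that depends only on $a$, $\om_0$ and $L_0$. This contradicts global existence and proves Theorem \ref{thm:all}. \qed

\appendix
\section{The Hilbert transform and compactness}

\begin{lem}\label{lem:H}
\textup{(a)} If $h\in L^2(\R)$ is odd and compactly supported, then $H(yh)=yHh$ and $\int_0^\infty yh\,Hh\,dy=0$.

\textup{(b)} If $\beta\in C_c(\R)$, then $[\beta,H]$ is compact on $L^2(\R)$.

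\textup{(c)} Let $W\in C_c^\infty(\R)$ be odd and $U=\cK W$. On any line $\operatorname{Re}z=\text{const}\in(0,1)$, the Mellin transforms of $U_y-U_y(0)$ and $U/y-U_y(0)$ are $-\cot(\pi z/2)\widehat W$ and $-\cot(\pi z/2)\widehat W/(z+1)$, respectively.
\end{lem}

\begin{proof}
(a) We have $H(yh)=yHh-\frac1\pi\int h$, and $\int h=0$. Since $H$ is antisymmetric, $\int_\R yh\,Hh=-\int_\R h\,H(yh)=-\int_\R yh\,Hh$. The integrand is even.

(b) For $\beta\in C_c^\infty$, the kernel $(\beta(x)-\beta(y))/(x-y)$ is square integrable. The general case follows by uniform approximation.

(c) We have the multiplicative convolution
\[
U_y(y)-U_y(0)=-\frac2\pi\,\mathrm{p.v.}\int_0^\infty\frac{W(yr)}{1-r^2}\frac{dr}r,
\]
and $\mathrm{p.v.}\int_0^\infty\frac{r^{z-1}}{1-r^2}dr=\frac\pi2\cot\frac{\pi z}2$ for $0<\operatorname{Re}z<2$. Averaging over $(0,y)$ has the multiplier $1/(z+1)$.
\end{proof}

\begin{lem}\label{lem:ehrling}
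Let $X$ be a Hilbert space that embeds continuously in a Banach space $Y$, and let $K$ be a compact operator from $X$ to a Banach space. For every $\e>0$ there is $C_\e$ such that $\|K\eta\|\le\e\|\eta\|_X+C_\e\|\eta\|_Y$.
\end{lem}

\begin{proof}
Otherwise there are unit vectors $\eta_n\in X$ with $\|\eta_n\|_Y\to0$ and $\|K\eta_n\|\ge\e$. Then $\eta_n\rightharpoonup0$ in $X$, so $K\eta_n\to0$, a contradiction.
\end{proof}

\begin{lem}[Hennion \cite{Hen}]\label{lem:hennion}
Let the Banach space $X$ embed compactly in a Banach space $Y$. Let $S$ be a bounded operator on $X$ such that $\|S^n\eta\|_X\le\vartheta^n\|\eta\|_X+C_n\|\eta\|_Y$ for all $n\ge1$. Then the essential spectral radius of $S$ is at most $\vartheta$.
\end{lem}

In Section \ref{sec:stab}, the hypothesis follows by iterating \eqref{eq:LY}, since $S$ is also bounded on $Y$.

\end{document}
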